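\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Forb}{Forb}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathbf G}

\begin{document}

\title[Metrically homogeneous graphs and their forbidden cycles]{The classification of metrically homogeneous graphs and their forbidden cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hubi\v cka, Kompatscher and Kone\v cn\'y listed the edge-labelled cycles forbidden in the primitive 3-constrained metrically homogeneous graphs of finite diameter. We determine the forbidden subgraphs of every countable metrically homogeneous graph of generic type. The graph may be bipartite, antipodal or of infinite diameter, and it is not assumed to belong to Cherlin's catalogue.

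The main step is a proof of Cherlin's classification conjecture: every such graph is determined by numerical constraints on triangles together with Henson constraints. Thus the catalogue is complete.
\end{abstract}

\maketitle

\section{Introduction}
Equip a countable connected graph with its path metric $d$. The graph is called \emph{metrically homogeneous} if each isometry between two finite sets of vertices is the restriction of an automorphism. Cameron~\cite{Cam98} asked for a classification of these graphs. Cherlin~\cite{Che11,Che22} built a catalogue of examples and conjectured that there are no others.

Hubi\v cka, Kompatscher and Kone\v cn\'y~\cite{HKK} decided which partial assignments of distances can be realised in such a graph, by giving an explicit family of forbidden cycles. Their theorem assumes that the graph is primitive, has finite diameter, and is \emph{3-constrained}, that is, determined by its forbidden triangles. We remove all three assumptions for graphs of generic type (Theorem~\ref{thm:cycles}). To remove the last one, we prove Cherlin's conjecture (Theorem~\ref{thm:class}).

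\subsection{Motivation}
Knowing the obstacles to completing a partial structure is the usual starting point for finding Ramsey expansions~\cite{HN19}. Aranda et al.~\cite{Aranda} carried this out for the catalogue, and their ``magic'' completion algorithm is the basis of~\cite{HKK}. Their results are stated for graphs from the catalogue, and Theorem~\ref{thm:class} makes that hypothesis superfluous. For example, every infinite metrically homogeneous graph which is not tree-like has a precompact Ramsey expansion.

In diameter at most $2$, the classification of the infinite graphs is the theorem of Lachlan and Woodrow~\cite{LW80}. Amato, Cherlin and Macpherson~\cite{ACM} proved the conjecture in diameter $3$. Cherlin~\cite{Che22} classified the 3-constrained graphs and developed a general local theory. A footnote in~\cite{Aranda} reports that an unpublished proof of the conjecture has been claimed on Cherlin's website. We have not seen that proof and make no use of it. Our proof of Theorem~\ref{thm:class} relies only on the Lachlan--Woodrow theorem.

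\subsection{Graphs of generic type}
A metrically homogeneous graph $\Gamma$ of diameter $3\leq\delta\leq\infty$ is of \emph{generic type} if the graph induced on the neighbours of a vertex is primitive, and the common neighbours of two vertices at distance $2$ contain an infinite independent set. The other graphs of diameter at least $3$ are known: by~\cite{Che11} they are finite (see~\cite{Cam80}) or \emph{tree-like}, that is, regular trees of cliques.

We call $\Gamma$ \emph{antipodal} if $\delta<\infty$ and each vertex has exactly one vertex at distance $\delta$, its \emph{antipode}. We write $\omega\in\{2,3,\ldots,\infty\}$ for the clique number of $\Gamma$. A \emph{triangle} is a metric space with three points.

\begin{definition}[Parameters]
Let $K_1$ and $K_2$ be the infimum and the supremum of those $k$ for which $\Gamma$ contains a triangle with sides $k,k,1$. If there is no such $k$, that is, if $\Gamma$ is bipartite, then $K_1=\infty$ and $K_2=0$. For $\varepsilon\in\{0,1\}$, let $C_\varepsilon$ be the least integer of parity $\varepsilon$ which exceeds $2\delta$ and all perimeters of parity $\varepsilon$ of triangles in $\Gamma$. If $\delta=\infty$ then $C_\varepsilon=\infty$. Put $C=\min(C_0,C_1)$.

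The class $\A=\A^\delta_{K_1,K_2,C_0,C_1}$ consists of the finite metric spaces with integer distances at most $\delta$ in which every triangle, with perimeter $p$ and shortest side $m$, satisfies
\[
p<C_0\ \text{ if $p$ is even},\qquad 2K_1<p<\min(2K_2+2m,C_1)\ \text{ if $p$ is odd}.
\]
Let $\mathcal S$ be the family of minimal members of $\A$ which do not embed in $\Gamma$.
\end{definition}

\subsection{Our results}
\begin{theorem}\label{thm:class}
Let $\Gamma$ be a metrically homogeneous graph of generic type. Then $\A$ is an amalgamation class, and the finite subspaces of $\Gamma$ are the members of $\A$ with no subspace in $\mathcal S$. Moreover:
\begin{enumerate}
\item if $\Gamma$ is not antipodal, then all nonzero distances in members of $\mathcal S$ are equal to $1$ or $\delta$;
\item if $\Gamma$ is antipodal, then each member of $\mathcal S$ has $\omega+1$ points and consists of two cliques, one possibly empty, at mutual distance $\delta-1$.
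\end{enumerate}
\end{theorem}
The spaces in (1) and (2) are known as \emph{Henson constraints} and \emph{antipodal Henson constraints}. The theorem thus says that $\Gamma$ belongs to the catalogue. Cherlin~\cite{Che22} has determined which parameters and constraints occur.

A \emph{$\delta$-edge-labelled graph} is a finite graph whose edges are labelled by positive integers not exceeding $\delta$. Homomorphisms preserve edges and their labels, and we regard $\Gamma$ as a complete graph labelled by $d$. The class $\Forb(\mathcal F)$ consists of the $\delta$-edge-labelled graphs which admit no homomorphism from a member of $\mathcal F$.

\begin{definition}[Forbidden cycles]\label{def:F}
For a labelled cycle of perimeter $p$, let $\sigma_i$ be the sum of its $i$ largest labels minus the sum of the others, with $\sigma_i=-\infty$ if there are fewer than $i$ edges. The family $\mathcal F$ consists of the cycles with $\sigma_1>0$, the cycles with odd $p<2K_1$, and, when $\delta<\infty$, the following ones.
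\begin{enumerate}
\item If $\Gamma$ is bipartite: those with $\sigma_{2n+1}>n(C_0-2)$ for some $n\geq1$.
\item If $\Gamma$ is not bipartite: those with odd $p$ and $\sigma_{2n+2}>2K_2+n(C-1)$ for some $n\geq0$, together with
\begin{enumerate}
\item if $|C_0-C_1|=1$, those with $\sigma_{2n+1}>n(C-1)$ for some $n\geq1$;
\item if $|C_0-C_1|>1$, those with $\sigma_3\geq C_\varepsilon$, where $\varepsilon$ is the parity of $p$, and also the cycle $(5,5,5,5,5)$ if $(\delta,K_1,K_2,C_0,C_1)=(5,3,3,16,13)$.
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{definition}[Henson obstacles]
Put $\mathcal H=\mathcal S$, unless $\Gamma$ is antipodal and $\mathcal S\neq\emptyset$. In that case $\mathcal H$ consists of the graphs built as follows. Take $\omega+1$ disjoint trees with all edges labelled $\delta$, and give each vertex a sign so that adjacent vertices have opposite signs. Join every two trees by one edge, labelled $1$ if its ends have the same sign and $\delta-1$ otherwise.
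\end{definition}

\begin{theorem}\label{thm:cycles}
Let $\Gamma$ be a metrically homogeneous graph of generic type. A $\delta$-edge-labelled graph has a homomorphism to $\Gamma$ if and only if it belongs to $\Forb(\mathcal F\cup\mathcal H)$. If $\Gamma$ is not antipodal, the homomorphism can be chosen injective.
\end{theorem}
The theorem of~\cite{HKK} is the case where $\Gamma$ is primitive, 3-constrained and of finite diameter. We use it in Section~\ref{sec:primitive} and nowhere else.

\section{Proof strategy}
Fix $\Gamma$ of generic type. Let $N(x)$ be the set of neighbours of $x$, and let $\Gamma_i(a)$ be the set of vertices at distance $i$ from $a$. The \emph{level} of a vertex is its distance from a base vertex, which is called $a$ unless we say otherwise. Let $I$ be the set of integers $0\leq i\leq\delta$. A function $f\colon A\to I$ on a set of vertices is \emph{realised} by $x$ if $d(x,b)=f(b)$ for all $b\in A$.

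Let $T\subseteq I^3$ be the set of triples of distances between three vertices, not necessarily distinct, and put $T(i,j)=\{k:(i,j,k)\in T\}$. Considering a geodesic gives $\min T(i,j)=|i-j|$. Let $P$ be the graph on $I$ in which $i$ has neighbourhood $P(i)=T(1,i)$. It is the path $0,1,2,\ldots$ with loops at the elements of
\[L=\{i:(i,i,1)\in T\}.\]
For $S\subseteq I$ put $P(S)=\bigcup_{i\in S}P(i)$. The levels along a walk in $\Gamma$ form a walk in $P$. By homogeneity, each vertex of level $i$ has neighbours of all levels in $P(i)$. In particular, if $\Gamma$ is antipodal and $a'$ is the antipode of $a$, then $d(a',v)=\delta-d(a,v)$ for all $v$. In that case $T$ is invariant under $(i,j,k)\mapsto(\delta-i,\delta-j,k)$.

The proof rests on the following device. Suppose that $0<d(x,b)<\delta$ for all $b$ in a finite set $B$. For each $b$, choose one neighbour of $x$ closer to $b$ and one farther from $b$. Every common neighbour of these \emph{pins} has the same distances to $B$ as $x$. To change $d(x,a)$ while keeping the distances to $B$, it is therefore enough to find a common neighbour of the pins on a different level. By homogeneity, this problem involves only $a$ and the pins, and no longer $B$.

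Section~\ref{sec:common} studies such common neighbours. Sections~\ref{sec:triangles} and~\ref{sec:convex} determine $T$ and show that suitable pins exist. In Section~\ref{sec:extension} we use them to realise one-point extensions with at most one distance $\delta$. Theorem~\ref{thm:class} then follows by a single amalgamation in Section~\ref{sec:henson}, and Section~\ref{sec:cycles} deduces Theorem~\ref{thm:cycles}.

Several ingredients have predecessors. Forcing a distance by auxiliary points is standard in amalgamation arguments~\cite{ACM,Che22}. The first part of Lemma~\ref{lem:twin} and Lemmas~\ref{lem:levels} and~\ref{lem:spheres} belong in substance to Cherlin's local theory~\cite{Che11,Che22}, and Proposition~\ref{prop:triangles} is his in the 3-constrained case. Lemma~\ref{lem:local} resembles the triangle and quadrangle conditions of metric graph theory~\cite{BC08}. The choice of distance in Lemma~\ref{lem:amalg} imitates the magic completion~\cite{Aranda}.

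\section{Common neighbours}\label{sec:common}
The Lachlan--Woodrow theorem~\cite{LW80} states that a countably infinite homogeneous graph is, up to complementation, a disjoint union of cliques of equal size, the generic graph with no $n$-clique for some $n\geq3$, or the random graph.

Call a finite graph \emph{small} if it has no clique of size $\omega$. We view it as a metric space with distances $1$ and $2$. The graph $N(x)$ is homogeneous and primitive, and contains an infinite independent set. Hence its finite subgraphs are exactly the small graphs, and it has the \emph{extension property}: an embedding into $N(x)$ of an induced subgraph of a small graph extends to the whole small graph.

\begin{lemma}\label{lem:twin}
The common neighbours of two vertices at distance $2$ contain every small graph. Consequently, for every finite $Y\subseteq N(x)$ there is $x'$ with $d(x,x')=2$ and $Y\subseteq N(x')$. If $\omega\geq3$ and $v\in N(x)\setminus Y$, we can also require $d(x',v)=2$.
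\end{lemma}
\begin{proof}
Let $D$ be the graph of common neighbours. For $\omega=2$ the first claim is part of the definition of generic type. Let $\omega\geq3$ and $w\in D$. By the extension property of $N(w)$, the graph $D\cap N(w)$ contains every finite graph with no $(\omega-1)$-clique. This settles $\omega=\infty$. For finite $\omega$, the graph $D$ is homogeneous, has clique number $\omega-1$ and contains arbitrarily large induced stars. So it contains all small graphs or is complete multipartite. In the second case it omits the graph consisting of an edge and an isolated vertex. Hence $\omega=3$ and $D$ is complete bipartite with infinite parts.

To exclude this, take an edge $w_1w_2$ and a vertex $w_0$ adjacent to neither end, all in some $N(u)$. Two adjacent common neighbours of $w_0,w_1,w_2$ would give a $4$-clique, and two non-adjacent ones would contradict the form of $D$. So $u$ is the only one. All vertices of $N(w_0)\cap N(w_1)$ other than $u$ are therefore at distance $2$ from $w_2$. They form one orbit under the automorphisms fixing $w_0,w_1,w_2$, and these automorphisms fix $u$. But some of them are adjacent to $u$ and some are not, a contradiction.

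The second claim follows by homogeneity. For the third, add to $Y$ a common neighbour of $x$ and $v$, so that we only need $x'$ not adjacent to $v$. Suppose that this is impossible. Fix $x'\in\Gamma_2(x)$ and let $D=N(x)\cap N(x')$. By homogeneity,
\begin{equation}\label{eq:closed}
\text{if $Y^*\subseteq D$, $v^*\in N(x)$ and $(Y^*,v^*)\cong(Y,v)$, then $v^*\in D$.}
\end{equation}
Let $w\in N(x)$. Starting from $w$, build an abstract small graph in three rounds. In each round, attach to every vertex $u$ of the previous round a new set $Y_u$ with $(Y_u,u)\cong(Y,v)$, adding no other edges. Embed the set $Z$ of third-round vertices in $D\setminus\{w\}$, and add to our graph the edges between $w$ and $Z$ which are present in $\Gamma$. It stays small, since a clique using such an edge lies in $Z\cup\{w\}$. So it embeds in $N(x)$ over $Z\cup\{w\}$, and \eqref{eq:closed}, applied round by round, gives $w\in D$. Thus $N(x)\subseteq N(x')$. This is false, because $x$ has a neighbour at distance $3$ from $x'$.
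\end{proof}

\begin{lemma}\label{lem:levels}
Let $1\leq i<\delta$. Each vertex of level $i\pm1$ has every small graph among its neighbours of level $i$. If a finite subset of $\Gamma_i(a)$ has a common neighbour, then it has one of level $i-1$ and one of level $i+1$. If $\omega\geq3$, then $i\in L$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:twin} to the vertices of levels $i-1$ and $i+1$ on a geodesic starting at $a$, and use homogeneity.
\end{proof}

\begin{lemma}\label{lem:spheres}
Any two vertices of $\Gamma_i(a)$ are joined by a sequence in $\Gamma_i(a)$ whose consecutive terms have a common neighbour. If $\delta<\infty$ and $\Gamma$ is not antipodal, then each vertex of level $\delta-1$ has at least two neighbours of level $\delta$, and either $2\in T(\delta,\delta)$ or $\Gamma_\delta(a)$ is an infinite clique.
\end{lemma}
\begin{proof}
The first claim is clear for $i\leq1$. The set $\Gamma_{i+1}(a)$ is the union of the sets $U_p=N(p)\cap\Gamma_{i+1}(a)$ with $p\in\Gamma_i(a)$. By Lemma~\ref{lem:levels}, $U_p$ meets $U_{p'}$ whenever $p$ and $p'$ have a common neighbour. This gives the first claim by induction. It also shows that if the sets $U_p$ are singletons for $i=\delta-1$, then $\Gamma$ is antipodal.

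Suppose that $\Gamma$ is not antipodal and $2\notin T(\delta,\delta)$. By the first claim, $\omega\geq3$ and $\Gamma_\delta(a)$ is connected, hence a clique. Let $u\in\Gamma_\delta(a)$ and suppose that $Z=\Gamma_\delta(a)\setminus\{u\}$ is finite. All vertices of $N(u)\setminus Z$ have level $\delta-1$. So whether two of them have the same neighbours in $Z$ depends only on their distance. By the extension property, those with no neighbour in $Z$ include both adjacent and non-adjacent pairs. Hence none of them has a neighbour in $Z$, contrary to the extension property.
\end{proof}

\begin{lemma}\label{lem:interval}
The set $L$ consists of all integers between $K_1$ and $K_2$, or is empty.
\end{lemma}
\begin{proof}
Suppose that $l<l'$ are in $L$ and $l+1\notin L$. Call an edge \emph{$x$-low} if both its ends lie in $\Gamma_t(x)$ for some $t\leq l$. Let $\lambda_x(\gamma)$ be the number of $x$-low edges of a walk $\gamma$, modulo $2$. A walk of length $2$ from $\Gamma_i(x)$ to $\Gamma_j(x)$ has $\lambda_x=1$ exactly when $|i-j|=1$ and $\min(i,j)\leq l$, so its value depends only on its ends. The penultimate vertices of two geodesics of length $k\geq2$ with the same ends have a common neighbour at distance $k-2$ from the start, by Lemma~\ref{lem:levels}. By induction, $\lambda_x$ of a geodesic depends only on its ends.

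Take an edge $xy$, vertices $z\in\Gamma_l(x)\cap\Gamma_l(y)$ and $z'\in\Gamma_{l'}(x)\cap\Gamma_{l'}(y)$, and a geodesic $\gamma$ from $z$ to $z'$. Some automorphism fixes $z,z'$ and exchanges $x,y$. Hence $\lambda_x(\gamma)=\lambda_y(\gamma)$.

Let $B=\{v:d(v,x)=d(v,y)\leq l\}$. We claim that an edge has exactly one end in $B$ if and only if it is low for exactly one of $x,y$. Note that $v$ is equidistant from $x$ and $y$ if and only if $d(v,x)+d(v,y)$ is even, and that consecutive elements of $L$ are both at most $l$ or both greater than $l$. If both distances change along the edge, then it is low for neither vertex, and both or neither of its ends are in $B$. If neither distance changes, then it is low for both vertices or for neither, and again both or neither of its ends are in $B$. If exactly one distance is constant, say equal to $i$, then exactly one end is equidistant, and both conditions say that $i\leq l$. This proves the claim. As $z\in B$ and $z'\notin B$, we get $\lambda_x(\gamma)\neq\lambda_y(\gamma)$, a contradiction.
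\end{proof}

\begin{definition}[Pins]
A distance $s\geq1$ is \emph{regular} if $s<\delta$ or $s=\delta=K_1$. So only $\delta$ can be \emph{irregular}. For regular $s$ put $s^-=s-1$ and $s^+=\min(s+1,\delta)$. If $d(x,b)=s$, then \emph{$b$-pins} of $x$ are two neighbours $y^-,y^+$ of $x$ with $d(y^\pm,b)=s^\pm$.
\end{definition}
Pins exist, and $d(y^-,y^+)=2$ (when $K_1=\delta$, because $\omega=2$). Since $P(s^-)\cap P(s^+)=\{s\}$, every common neighbour of $y^-$ and $y^+$ is at distance $s$ from $b$.

\begin{lemma}\label{lem:separate}
Let $A$ be a finite set of vertices with $d(x,b)$ regular for all $b\in A$. Let $v\notin A$, where either $v=x$, or $v\in N(x)$ and $\omega\geq3$. If $\Gamma$ is antipodal, assume that the antipode of $v$ is not in $A$. Then some $x'$ has the same distances to $A$ as $x$ and satisfies $d(x',v)=2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:twin} it suffices to find $b$-pins different from $v$ for each $b\in A$. This is trivial if $v=x$. Otherwise, Lemmas~\ref{lem:levels} and~\ref{lem:spheres} give at least two choices for each pin, unless that pin is $b$ or the antipode of $b$.
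\end{proof}

\begin{lemma}\label{lem:star}
Let $H$ be a finite set of vertices, one of which is adjacent to all the others, and let $h\colon H\to I\setminus\{0\}$. Suppose that the vertices with irregular values form a clique, and that there are none if $\Gamma$ is antipodal. If the restriction of $h$ to each clique is realised, then $h$ is realised.
\end{lemma}
\begin{proof}
We use induction on $|H|$. If $H$ is not a clique, take non-adjacent $u,v\in H$ with $h(u)$ regular. Let $a$ realise $h$ on $H\setminus\{u\}$. Since $h$ is also realised on $H\setminus\{v\}$, there is $u'$ with $d(u',a)=h(u)$ and with the same distances to $H\setminus\{u,v\}$ as $u$. The vertices $u',v$ have a common neighbour in $H$, so $d(u',v)\leq2$. If $d(u',v)<2$, apply Lemma~\ref{lem:separate} to $u'$ with $A=\{a\}\cup(H\setminus\{u,v\})$ to make it $2$. Then $a$ realises $h$ on an isometric copy of $H$.
\end{proof}

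Call the distance $1$ \emph{critical}. If $\Gamma$ is antipodal, call $\delta-1$ critical too.

\begin{lemma}\label{lem:clique}
Let $\omega\geq3$, let $Q$ be a finite clique, and let $h\colon Q\to\{r,r+1\}\cap I$, where $r\geq1$. Suppose that $h$ takes the value $\delta$ at most once, unless $\Gamma_\delta(a)$ is an infinite clique. If $|Q|=\omega$, suppose also that $h$ is not a critical constant. Then $h$ is realised.
\end{lemma}
\begin{proof}
It suffices to find a clique with the right number of vertices on each level.

If $\delta$ occurs exactly once, use Lemma~\ref{lem:levels}. If it occurs more often, then $\omega=\infty$. Take $Q'\subseteq\Gamma_\delta(a)$ of the required size and a further $z\in\Gamma_\delta(a)$. By the extension property of $N(q)$, where $q\in Q'$, we can enlarge $Q'$ to a clique by adding any number of vertices at distance $2$ from $z$. These have level $\delta-1$. So assume that all values are less than $\delta$.

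Suppose that both values occur. On a geodesic from $a$, take $z,w,z'$ of levels $r-1,r+1,r+2$. Choose a clique $Q'\subseteq N(z)\cap N(w)$ of size $|h^{-1}(r)|$. Its vertices have level $r$ and are at distance $2$ from $z'$. Add to $Q'\cup\{z'\}$ an abstract clique $Q''$ of size $|h^{-1}(r+1)|$, joined to all of $Q'\cup\{z'\}$. Deleting a vertex of $Q''$ from this graph leaves a small graph, so the graph embeds isometrically in $\Gamma$. Embed it over $Q'\cup\{z'\}$. Then $Q''$ lies on level $r+1$, as required.

Finally, let $h$ be constant with value $m$. If $|Q|<\omega$, use Lemma~\ref{lem:levels}. Otherwise $m$ is not critical. Take $w,w'$ at distance $2$, of levels $m-1$ and $m+1$, and a clique $Q'\subseteq N(w)\cap N(w')$ of size $\omega-1$. By Lemma~\ref{lem:separate}, we can move the vertices of $Q'$ so as to change their distances to $w$ and $w'$ to $2$, one distance at a time, keeping all other distances in $Q'\cup\{a,w,w'\}$. Now $Q'\cup\{w,w'\}$ is a small graph, so it has a common neighbour. This neighbour has level $m$ and completes the clique.
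\end{proof}

\section{Triangles}\label{sec:triangles}
\begin{lemma}\label{lem:local}
Let $u,v$ be at distance $2$, with levels $i,j$, and let $m\in P(i)\cap P(j)$. Then $u,v$ have a common neighbour of level $m$, except possibly when $i=j=m=\delta$ is irregular.
\end{lemma}
\begin{proof}
This is trivial if $P(i)\cap P(j)=\{m\}$. It follows from Lemma~\ref{lem:levels} if $i=j<\delta$ and $m\neq i$. In the remaining cases $i,j,m$ are nonzero, and they differ from $\delta$ if $\Gamma$ is antipodal. If $i$ or $j$ is regular, apply Lemma~\ref{lem:star} to a path with three vertices and values $i,m,j$.

This leaves $i=j=\delta$ and $m=\delta-1$. If the claim fails, then $\Gamma_\delta(a)$ contains all common neighbours of each of its pairs at distance $2$. Take non-adjacent $y,y'\in N(u)\cap N(v)$, and $z\in N(u)$ of level $\delta-1$. Lemma~\ref{lem:twin} gives $u'\in\Gamma_2(u)$ adjacent to $y,y',z$. Then $\Gamma_\delta(a)$ contains $y,y'$, hence $u'$, hence $z$, a contradiction.
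\end{proof}

A shortest walk of prescribed parity from $i$ to $j$ in $P$ is of one of two kinds. Either it is monotone, or it uses one loop and is monotone before and after it. That loop is at an $l\in L$ which minimises $|i-l|+|l-j|$, and the minimum is $\max(|i-j|,2K_1-i-j,i+j-2K_2)$. So, writing $p=i+j+k$, there is a walk of length $k$ from $i$ to $j$ if and only if
\begin{equation}\label{eq:walk}
k\geq|i-j|,\quad\text{and}\quad 2K_1<p<2K_2+2k\ \text{ if $p$ is odd.}
\end{equation}

\begin{lemma}\label{lem:descent}
Let $u,v$ have levels $i,j$ and distance $k\geq1$. Let $i'\in P(i)$, and suppose that $P$ has a walk of length $k-1$ from $i'$ to $j$. Then $(i',j,k-1)\in T$. Moreover, $u$ has a neighbour of level $i'$ at distance $k-1$ from $v$, except possibly when $k=2$ and $i=i'=j=\delta$ is irregular.
\end{lemma}
\begin{proof}
In the exceptional case $\delta\in L$, so the first claim holds. It remains to prove the second, by induction on $k$. The case $k=1$ is trivial, and $k=2$ is Lemma~\ref{lem:local}. Let $k\geq3$, and let $u_1$ be a neighbour of $u$ closer to $v$. We may assume that its level $i_1$ differs from $i'$.

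We claim that some $h\in P(i_1)\cap P(i')$ is joined to $j$ by a walk of length $k-2$. If $i$ is so joined, take $h=i$. Otherwise we have two shortest walks of the same parity from $i$ to $j$ with different first steps. They use different loops, which must then lie between $i$ and $j$. So one walk begins with the loop at $i$, and the other with a step towards $j$, to $h=i\pm1$. Here $h\in L$ by Lemma~\ref{lem:interval}, and $|h-j|=k-2$. This proves the claim.

If $h=\delta$ is irregular, then $\{i_1,i'\}=\{\delta-1,\delta\}\subseteq L$. In this case $P(\delta)\subseteq P(\delta-1)$, and we replace $h$ by $\delta-1$. By induction, $u_1$ has a neighbour $u_2$ of level $h$ with $d(u_2,v)=k-2$. Lemma~\ref{lem:local} gives a common neighbour of $u$ and $u_2$ of level $i'$.
\end{proof}

\begin{proposition}\label{prop:triangles}
A triangle embeds in $\Gamma$ if and only if it belongs to $\A$. If $\Gamma$ is not bipartite, then $K_1+K_2\geq\delta$, and in particular $K_2\geq2$.
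\end{proposition}
\begin{proof}
Let $W$ be the set of triples in $I^3$ which satisfy \eqref{eq:walk} in every order. Then $T\subseteq W$, and we must show that $T$ is cut out of $W$ by the bounds $C_0$ and $C_1$.

The triples of $W$ with a given perimeter $p$ are the integer triples with sum $p$ and entries in a certain interval. One can pass from any of them to any other, within this set, by steps which raise one entry by $1$ and lower another by $1$. By Lemma~\ref{lem:descent}, either all or none of them lie in $T$.

Write a triple of $T$ with perimeter $p$ as $(t_2+t_3,t_1+t_3,t_1+t_2)$. Membership in $W$ means that all $t_n\geq0$ and, if $p$ is odd, that all $t_n<K_2$ and $p>2K_1$. If the perimeter $p-2$ occurs in $W$, then the largest $t_n$ is at least $1$, and lowering it by $1$ gives a triple of $W$. By Lemma~\ref{lem:descent} this triple is in $T$. So for each parity, the perimeters occurring in $T$ form an initial segment of those occurring in $W$.

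For each $n\in I$ we have $(n,n,0)\in T$. If $\Gamma$ is not bipartite and $n\geq K_1$, take an edge $xy$ in $\Gamma_{K_1}(a)$, and a vertex $b$ with $d(b,x)=n$ and $d(b,a)=n-K_1$. Then $d(b,y)\in\{n-1,n\}$, so $T$ contains $(n,n,1)$ or $(n-1,n-K_1,K_1)$. Thus the even and odd segments reach at least $2\delta$ and $2\delta-1$ respectively, and they are unbounded if $\delta=\infty$. This proves the first claim. Either triple gives $K_1+K_2\geq n$, the second by \eqref{eq:walk}.
\end{proof}

\section{Convex sets of distances}\label{sec:convex}
For distinct $r,r'\in I$ put $R(r,r')=P(r)\cap P(r')$. Call $r,r'$ \emph{linked} if this set is nonempty. This means that they differ by $2$, or that they differ by $1$ and one of them is in $L$. A finite nonempty $S\subseteq I$ is \emph{connected} if it is connected under this relation. It is \emph{convex} if, in addition, $P(m)\subseteq S$ whenever $R(r,r')=\{m\}$ for some distinct $r,r'\in S$. By Lemma~\ref{lem:spheres}, every $T(i,j)$ is connected.

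\begin{observation}\label{obs:convex}
Let $S$ be connected.
\begin{enumerate}
\item\label{c:par} If $S$ contains numbers of both parities, then it meets $L$.
\item\label{c:gap} If $\min S<s<\max S$ and $s\notin S$, then $s-1,s+1\in S$.
\item\label{c:cut} If $s\leq K_1$ and $S$ meets both $\{s-2,s-4,\ldots\}$ and its complement, then $s\in S$. The same holds for $s\geq K_2$ and $\{s+2,s+4,\ldots\}$.
\item\label{c:meet} If $r,r+1$ are linked and $S$ meets both $P(r)$ and $P(r+1)$, then it meets $R(r,r+1)$.
\item\label{c:conv} If $S$ is convex, then it contains $L\cap[\min S,\max S]$. It also contains every $s$ lying between two elements of $S$ which have the parity of $s$.
\end{enumerate}
\end{observation}
\begin{proof}
The first three claims follow from the description of linked pairs. For \eqref{c:meet}, use \eqref{c:gap} if both $r,r+1\in L$, and \eqref{c:cut} otherwise. For \eqref{c:conv}, use \eqref{c:gap} and convexity if $s\in L$, and \eqref{c:cut} otherwise.
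\end{proof}

\begin{lemma}\label{lem:pins}
Let $s$ be regular and $d(a,b)=e\geq1$. Then $T(s,e)$ is convex. If $r<r'$ are linked elements of $T(s,e)$, then every $x\in\Gamma_s(b)$ of level $r$ or $r'$ has $b$-pins with levels in $R(r,r')$. They can be chosen so that each pin other than $b$ has regular level.
\end{lemma}
\begin{proof}
Put $R=R(r,r')$. We first find $m^\pm\in R\cap T(s^\pm,e)$. If $r'=r+2$, there is a walk $s^\pm,s,\ldots,e$ of length $r+1$ in $P$. So Lemma~\ref{lem:descent}, applied to $(s,e,r+2)$, gives $r+1\in T(s^\pm,e)$. If $r'=r+1$, note that $T(s^\pm,e)$ meets both $P(r)$ and $P(r')$, and use Observation~\ref{obs:convex}\eqref{c:meet}.

Suppose that $m^\pm=\delta$ is irregular and $s^\pm\geq1$. Then $r=\delta-1$, $r'=\delta$ and $K_1<\delta=K_2$. Also $s^\pm+e\geq\delta$ and $|s^\pm-e|\leq\delta-1$. By \eqref{eq:walk} there is a walk of length $\delta-1$ from $s^\pm$ to $e$. Lemma~\ref{lem:descent}, applied to $(s,e,\delta)$, allows us to replace $m^\pm$ by $\delta-1$. So we may assume that $m^\pm$ is regular unless $s^\pm=0$.

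Let $x\in\Gamma_s(b)$ have level $r$. As $r<\delta$, the exception in Lemma~\ref{lem:descent} does not arise below. Applying that lemma to $x$ and $b$ gives a pin $y^-$ of level $m^-$. For the other pin, take any $y\in\Gamma_{s^+}(b)$ of level $m^+$. By homogeneity, it suffices to show that $y$ has a neighbour in $\Gamma_s(b)$ of level $r$. If $s^+=s+1$, apply the lemma to $y$ and $b$. If $s^+=s$, then $L=\{\delta\}$ and so $m^+=r+1$. In this case apply it to $y$ and $a$, with base vertex $b$.

By Lemma~\ref{lem:local}, the pins $y^-,y^+$ have common neighbours of all levels in $P(m^-)\cap P(m^+)$, and these lie in $\Gamma_s(b)$. Taking the level $r'$ and using homogeneity proves the claim about pins for $r'$. If $R=\{m\}$, we also get $P(m)\subseteq T(s,e)$. So $T(s,e)$ is convex.
\end{proof}

The set $T(\delta,\delta)$ need not be convex, but the following Helly property still holds.

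\begin{lemma}\label{lem:helly}
Let $\mathcal X$ be a nonempty family of pairwise intersecting sets, each convex or equal to $T(\delta,\delta)$. Then $J=\bigcap\mathcal X$ is nonempty. More precisely, let $\alpha$ be the largest of their minima and $\beta$ the smallest of their maxima.
\begin{enumerate}
\item If $\beta<K_1$ then $\beta\in J$. If $\alpha>K_2$ then $\alpha\in J$.
\item If neither applies, then $[\alpha,\beta]$ meets $L$, and every $o\in[\alpha,\beta]\cap L$ lies in all convex members. If $o\notin J$, then $\delta\notin L$, and either $o=K_2$ and $o-1\in J$, or $o=K_1<K_2$ and $o+1\in J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $\alpha\leq\beta$. If $\beta<K_1$, then a member with maximum $\beta$ lies in $\{\beta,\beta-2,\ldots\}$, by Observation~\ref{obs:convex}\eqref{c:par}. Every member meets it and has an element at least $\beta$, so it contains $\beta$ by Observation~\ref{obs:convex}\eqref{c:cut}. The claim for $\alpha$ is symmetric.

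In (2), the convex members contain $o$ by Observation~\ref{obs:convex}\eqref{c:conv}. Suppose that $S^*=T(\delta,\delta)$ is a member and $o\notin S^*$. Then $o\pm1\in S^*$. If $\delta\in L$, then Lemma~\ref{lem:descent} applied to $(\delta,\delta,o+1)$ gives $o\in S^*$. So $\delta\notin L$.

Suppose that $K_1<o<K_2$, and let $t=o\pm1$, so that $t\in L$. In a triangle $(\delta,\delta,t)$, replace one end of the side $t$ by a neighbour at distance $t$ from the other end. This shows that $(\delta-1,\delta,t)\in T$. For $t=o-1$ we obtain a walk $\delta,\delta-1,\ldots,\delta$ of length $o$ in $P$. For $t=o+1$, Lemma~\ref{lem:descent} then gives $o\in S^*$, a contradiction. Hence $o\in\{K_1,K_2\}$.

We claim that each convex member $S$ contains $o-1$ or $o+1$. Take $t\in S\cap S^*$. We treat $t>o$; the case $t<o$ is symmetric. If $o+1\in L$, then $o+1\in S$. Otherwise $o=K_2$. Observation~\ref{obs:convex}\eqref{c:cut} for $S^*$ shows that $t-o$ is odd, and then for $S$ it shows that $o+1\in S$.

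If $o=K_2$, then $R(o,o+1)=\{o\}$, so convexity gives $o-1\in S$ in either case. Likewise $o+1\in S$ if $o=K_1$.
\end{proof}

\begin{lemma}\label{lem:amalg}
The class $\A$ is an amalgamation class. Suppose further that $\delta$ is finite and irregular, and that $\Gamma$ is not antipodal. Then any two spaces $Z\cup\{x\}$ and $Z\cup\{y\}$ in $\A$ have an amalgam in $\A$ with $1\leq d(x,y)\leq\delta-1$. If moreover $\Gamma$ is not bipartite and $2\in T(\delta,\delta)$, we can require $d(x,y)\geq2$.
\end{lemma}
\begin{proof}
It suffices to amalgamate one-point extensions, and we may assume $Z\neq\emptyset$. Consider the sets $T(d(x,b),d(b,y))$ for $b\in Z$. They intersect pairwise, because the triangles $xbb'$ and $ybb'$ embed in $\Gamma$ over a common copy of $bb'$. By Lemma~\ref{lem:helly} they have a common element, which we use as $d(x,y)$. If it is $0$, we identify $x$ with $y$.

Under the further assumptions we have $\alpha\leq\delta-1$ and $\beta\geq1$. If $2\in T(\delta,\delta)$, then even $\beta\geq2$. Indeed, for $i\geq1$ we then have $2\in T(i,i)$, and $3\in T(i,i+1)$ by Proposition~\ref{prop:triangles}, since $C_0>2\delta+2$.

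If $\Gamma$ is bipartite, then $\alpha,\alpha+2,\ldots,\beta$ are all common elements. We take $\alpha$, or $2$ if $\alpha=0$. Otherwise put $t=2$ if $2\in T(\delta,\delta)$, and $t=1$ if not. We have $K_1\leq\delta-1$ and $K_2\geq2$, so part (1) of Lemma~\ref{lem:helly} gives an element of $[t,\delta-1]$ whenever it applies. In part (2), the intervals $[\alpha,\beta]$, $L$ and $[t,\delta-1]$ intersect pairwise, and we choose $o$ in all three. If $o\notin J$, then $\delta\notin L$, so $2\in T(\delta,\delta)$ by Lemma~\ref{lem:spheres}. Hence $o\geq3$ and $K_2<\delta$, and the substitute $o\pm1$ lies in $[2,\delta-1]$.
\end{proof}

\section{One-point extensions}\label{sec:extension}
\begin{proposition}\label{prop:extension}
Let $A$ be a finite set of vertices, and let $f\colon A\to I\setminus\{0\}$ satisfy $(f(b),f(b'),d(b,b'))\in T$ for all $b,b'\in A$. Suppose that:
\begin{enumerate}[label=\textup{(E\arabic*)}]
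\item\label{E1} $f(b)$ is irregular for at most one $b$, and for none if $\Gamma$ is antipodal;
\item\label{E2} the set $A_1$ consisting of $f^{-1}(1)$ and, if $\Gamma$ is antipodal, of the antipodes of $f^{-1}(\delta-1)$, contains no clique of size $\omega$;
\item\label{E3} if $\delta\in L$ is irregular and $2\in T(\delta,\delta)$, then $f(b)\in\{1,\delta\}$ for at most one $b$.
\end{enumerate}
Then $f$ is realised.
\end{proposition}
\begin{proof}
The hypotheses pass to subsets, and we use induction on $|A|$. If all values are critical, then the distances in $A_1$ lie in $T(1,1)$. So $A_1$ is a small graph, and a common neighbour of $A_1$ realises $f$.

Otherwise choose $a\in A$ with $f(a)$ not critical, and irregular if possible. Put $B=A\setminus\{a\}$; we may assume $B\neq\emptyset$. By induction, $f|_B$ is realised by a vertex of some level $r_0$. The sets $T(f(b),d(a,b))$ for $b\in B$ are convex by Lemma~\ref{lem:pins}. Their intersection $J$ contains both $r_0$ and $f(a)$.

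\smallskip
\emph{The route.} We claim that there is a sequence $r_0,r_1,\ldots,r_n=f(a)$ in $J$ such that consecutive terms are linked, the terms $r_1,\ldots,r_{n-1}$ are regular, and, if $\omega\geq3$, every step except possibly the last has length $2$.

We use Observation~\ref{obs:convex}. If $\omega\geq3$, then $L$ contains all $1\leq i<\delta$, so $J$ is an interval and we move monotonically. Let $\omega=2$. If $r_0$ and $f(a)$ have the same parity, we again move monotonically in steps of $2$. Otherwise each of our convex sets meets $L$. If $t\in\{r_0,f(a)\}$ is less than $K_1$, then $J$ contains $K_1$ and those of $t,t+2,\ldots$ which are at most $K_1$. These join $t$ to $K_1$. Similarly, if $t>K_2$, we join it to $K_2$. Between two elements of $J\cap L$ we move in unit steps. This proves the claim.

\smallskip
\emph{One step.} Let $x$ realise $f|_B$ and have level $r=r_i$, and put $r'=r_{i+1}$. For each $b\in B$ choose $b$-pins of $x$ as in Lemma~\ref{lem:pins}, and let $Y$ be the set of all of them. It suffices to find a common neighbour of $Y$ of level $r'$, since it will again realise $f|_B$.

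If $|r-r'|=2$, then all of $Y$ lies on level $(r+r')/2$, and Lemma~\ref{lem:levels} applies.

Let $|r-r'|=1$. On $H=Y\cup\{x\}$ define $h(y)=d(y,a)$ for $y\in Y$, and $h(x)=r'$. Suppose that $a^*$ realises $h$. Then an automorphism which fixes $Y$ pointwise and sends $a^*$ to $a$ sends $x$ to the required vertex. So we only have to check the hypotheses of Lemma~\ref{lem:star}.

We have $h(Y)\subseteq R(r,r')\subseteq L$, so all values are nonzero. The value $h(x)$ is irregular only if $r'=f(a)=\delta$. A value $h(y)$ is irregular only if $\delta\in L$, $y\in B$ and $f(y)=1$. So there is no irregular value if $\Gamma$ is antipodal. There is at most one if $\delta\notin L$ or, by \ref{E3}, if $2\in T(\delta,\delta)$. In the remaining case $\Gamma_\delta(a)$ is an infinite clique, and the vertices with irregular values form a clique.

It remains to realise $h$ on cliques. If $\omega=2$, the maximal cliques are the edges $xy$, and $h(y)\in P(r')$. If $\omega\geq3$, then this is the last step, so $h(x)=f(a)$ is not critical. Every clique of size $\omega$ in $H$ contains $x$, and Lemma~\ref{lem:clique} applies.
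\end{proof}

\section{Henson constraints}\label{sec:henson}
\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Proposition~\ref{prop:triangles} and Lemma~\ref{lem:amalg}, the class $\A$ is an amalgamation class containing all finite subspaces of $\Gamma$, and each $X\in\mathcal S$ has at least four points. It remains to describe $X$.

\smallskip
\emph{Case 1: $\delta=\infty$, or $K_1=\delta$, or $\Gamma$ is antipodal.} If $\Gamma$ is antipodal, then $X$ has no pair $x,x'$ at distance $\delta$, for an embedding of $X\setminus\{x'\}$ would extend by sending $x'$ to the antipode of $x$. So all nonzero distances in $X$ are regular. Take $x\in X$, embed $X\setminus\{x\}$ in $\Gamma$, and consider $f=d(x,\cdot)$. Conditions \ref{E1} and \ref{E3} hold, so \ref{E2} must fail. Hence $X$ contains a clique of size $\omega+1$ or, in the antipodal case, a space which turns into such a clique when some points are replaced by antipodes. This subspace does not embed in $\Gamma$, so it is all of $X$. It has the stated form.

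\smallskip
\emph{Case 2: $\delta$ is finite and irregular, and $\Gamma$ is not antipodal.} Suppose that $x,a\in X$ are at distance $r$, where $1<r<\delta$. Put $Z=X\setminus\{x,a\}$. Add to $\{x,a\}$ two new points $c^-,c^+$ with
\[d(c^\pm,x)=1,\qquad d(c^\pm,a)=r\pm1,\qquad d(c^-,c^+)=2.\]
This four-point space embeds in $\Gamma$. Using Lemma~\ref{lem:amalg}, define the distances from $c^-$ to $Z$ one at a time, and then those from $c^+$. We obtain a space $X^+=X\cup\{c^-,c^+\}\in\A$. The distances between $c^\pm$ and $Z$ lie in $[1,\delta-1]$, and they lie in $[2,\delta-1]$ if $\Gamma$ is not bipartite and $2\in T(\delta,\delta)$.

By minimality, $Z\cup\{x\}$ and $Z\cup\{a\}$ embed in $\Gamma$. We extend each embedding to $c^-$ and then to $c^+$ by Proposition~\ref{prop:extension}. Conditions \ref{E1} and \ref{E3} hold because only one of $x,a$ is present. Condition \ref{E2} is automatic if $\Gamma$ is bipartite, and also if $\Gamma_\delta(a)$ is an infinite clique. Otherwise it holds because at most one value equals $1$.

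So $X^+\setminus\{a\}$ and $X^+\setminus\{x\}$ embed in $\Gamma$. By homogeneity, we may assume that the embeddings agree on $Z\cup\{c^-,c^+\}$. The points $c^\pm$ force the images of $x$ and $a$ to be at distance $r$. Thus $X$ embeds in $\Gamma$, a contradiction.
\end{proof}

The next lemma agrees with the restrictions on Henson constraints in~\cite{Che22}. We include the short proof.

\begin{lemma}\label{lem:nohenson}
We have $\mathcal S=\emptyset$ if $K_1=\delta$, or if $\Gamma_\delta(a)$ is an infinite clique. If $\Gamma$ is antipodal and $\mathcal S\neq\emptyset$, then $3\leq\omega<\infty$ and $\delta\geq4$.
\end{lemma}
\begin{proof}
In Case 1 above, $|X|=\omega+1$, so $3\leq\omega<\infty$. This excludes $K_1=\delta$. Suppose that $\Gamma$ is also antipodal with $\delta=3$. Take two disjoint cliques of size $\omega-1$ in $N(x)$, with no edges between them. One of them together with the antipodes of the other is a clique of size $2\omega-2>\omega$, which is absurd.

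Now let $T(\delta,\delta)=\{0,1\}$ and $X\in\mathcal S$. As $\omega=\infty$ and $(\delta,\delta,\delta)\notin T$, the space $X$ consists of two nonempty cliques $Q,Q'$ at distance $\delta$. We may assume that $Q$ contains distinct points $u,v$. Add a point $c$ at distance $2$ from $v$, at distance $1$ from $Q\setminus\{v\}$, and at distance $\delta-1$ from $Q'$. The result is in $\A$. By Proposition~\ref{prop:extension}, it embeds in $\Gamma$ after deleting either $u$ or $v$. Make these two embeddings agree on their common part. The images of $u$ and $v$ are distinguished by $c$ and are at distance $\delta$ from $Q'$, so they are adjacent. Thus $X$ embeds, a contradiction.
\end{proof}

\section{Forbidden cycles}\label{sec:cycles}
We now prove Theorem~\ref{thm:cycles}. No member of $\mathcal H$ maps to $\Gamma$. This is clear when $\mathcal H=\mathcal S$. Otherwise a homomorphism would send the positive vertices of each tree to one vertex and the negative ones to its antipode, and these $\omega+1$ vertices would form a clique. In each case below we show that no member of $\mathcal F$ maps to $\Gamma$, and that every $\G\in\Forb(\mathcal F\cup\mathcal H)$ does.

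\subsection{Infinite diameter}
The cycles of $\mathcal F$ do not map to $\Gamma$, by the triangle inequality and \eqref{eq:walk}. Given $\G$, we use the usual shortest path completion. Connect the components by bridges labelled $2$, and take the weighted path metric. It extends the labelling, since no cycle has $\sigma_1>0$, and it has no new distance $1$. A triangle of odd perimeter less than $2K_1$ would give a cycle of $\G$ with the same property. By Proposition~\ref{prop:triangles}, either $\Gamma$ is bipartite or $K_2=\infty$. So the completion lies in $\A$ and omits $\mathcal S$. By Theorem~\ref{thm:class} it embeds in $\Gamma$.

\subsection{Finite diameter, neither bipartite nor antipodal}\label{sec:primitive}
We use the main result of~\cite{HKK}. It is stated there for admissible parameters. In the range below, admissibility is equivalent to amalgamation, by Cherlin's Admissibility Theorem~\cite{Che22}.

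\begin{theorem}[\cite{HKK}]\label{thm:HKK}
Suppose that $3\leq\delta<\infty$, $1\leq K_1\leq K_2\leq\delta$ and $2\delta+2\leq C_0,C_1\leq3\delta+2$, and that $\A$ is an amalgamation class. Then the labelling of a $\delta$-edge-labelled graph extends to a metric from $\A$ on the same vertex set if and only if the graph lies in $\Forb(\mathcal F)$.
\end{theorem}

The only hypothesis left to check is $C_1>2\delta+1$. This is clear if $\delta\in L$. Otherwise $2\in T(\delta,\delta)$, so $(\delta,K_2,\delta+2-K_2)\in T$ by Proposition~\ref{prop:triangles}. Replace the vertex between the first two sides by a neighbour which keeps the distance $K_2$. This gives a triangle of perimeter $2\delta+1$.

So no member of $\mathcal F$ maps to $\Gamma$, and $\G$ has a completion in $\A$. If $\mathcal S=\emptyset$, we are done. Otherwise $\delta$ is irregular and $2\in T(\delta,\delta)$, by Lemma~\ref{lem:nohenson}. Use Lemma~\ref{lem:amalg} to choose again, one at a time, the distances on the non-edges of $\G$, now in $[2,\delta-1]$. Any member of $\mathcal S$ in the new completion is already present in $\G$. Hence there is none, and the completion embeds in $\Gamma$.

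\subsection{Finite diameter, bipartite or antipodal}
As in the last section of~\cite{HKK}, we represent a distance $g$ in two ways: by $g$ unit steps, or by one step of length $\delta$ and $\delta-g$ unit steps. A walk in a labelled graph has \emph{type} $(i,j)$ if some choice of representations for its edges has $i$ long steps and $j$ unit steps in total.

Let $\Sigma_{i,j}$ be the set of distances between the ends of sequences in $\Gamma$ with $i$ long steps and $j$ unit steps. By homogeneity, the order of the steps does not matter. In particular $\Sigma_{i,j+1}=P(\Sigma_{i,j})$. Call $(i,j)$ \emph{forbidden} if $0\notin\Sigma_{i,j}$. Both representations of every distance occur in $\Gamma$, so a cycle of forbidden type does not map to $\Gamma$.

\begin{lemma}\label{lem:types}
All sets $\Sigma_{i,j}$ are convex, and $\mathcal F$ consists of the cycles which have a forbidden type.
\end{lemma}
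\begin{proof}
For a cycle of perimeter $p$ and a given $i$, every possible $j$ has the parity of $i\delta+p$, and the least one is $i\delta-\sigma_i$.

Let $\Gamma$ be bipartite, and put $c=C_0-2-2\delta$. By Proposition~\ref{prop:triangles}, $T(\delta,e)=I\cap\{\delta-e,\delta-e+2,\ldots,\delta-e+c\}$. By induction,
\[\Sigma_{2n,0}=I\cap\{0,2,\ldots,nc\},\qquad\Sigma_{2n+1,0}=I\cap\{\delta,\delta-2,\ldots,\delta-nc\}.\]
So $(i,j)$ is forbidden exactly when $i\delta+j$ is odd, or when $i=2n+1$ and $j<\delta-nc$. For cycles this means that $p$ is odd or $\sigma_{2n+1}>n(C_0-2)$.

Let $\Gamma$ be antipodal and not bipartite. The symmetry of $T$ and the triangle inequality give $K_1+K_2=\delta$, $C_1=2\delta+1$ and $C_0=2\delta+2$. Here $\Sigma_{2n,0}=\{0\}$ and $\Sigma_{2n+1,0}=\{\delta\}$. By \eqref{eq:walk}, $(i,j)$ is forbidden exactly when $i$ is odd and $j<\delta$, or when $i$ is even and $j<2K_1$ is odd. Substituting $j=i\delta-\sigma_i$ gives the conditions of Definition~\ref{def:F}.

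In both cases $\Sigma_{i,0}$ is convex. It remains to see that $P(S)$ is convex whenever $S$ is connected. It is clearly connected. Let $r<r'$ be in $P(S)$ with $R(r,r')=\{m\}$. If $r'=r+1$, then $m\in S$ by Observation~\ref{obs:convex}\eqref{c:meet}. If $r'=r+2$, we only need $m\in P(S)$ when $m\in L$. But $S$ meets $[m-2,m]$ and $[m,m+2]$, and hence $\{m-1,m,m+1\}$.
\end{proof}

Thus $\G$ has no closed walk of forbidden type. We add the missing edges one at a time, keeping this property and allowing the label $0$ for the moment. Let $uv$ be a non-edge. The sets $\Sigma_{i,j}$, taken over the types of all walks from $u$ to $v$, intersect pairwise, because two such walks form a closed walk. By Lemma~\ref{lem:helly} they have a common element $g$, and we label $uv$ by $g$. If there is no such walk, we take $g=2$. A new closed walk splits into traversals of $uv$ and old walks with ends in $\{u,v\}$. Fix two vertices of $\Gamma$ at distance $g$ as the images of $u$ and $v$. Every type of each piece is realised in $\Gamma$ between the images of its ends, so the closed walk has no forbidden type.

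In the end we obtain a complete labelling $\bar d$. All its triples lie in $T$, since by Proposition~\ref{prop:triangles} and the computation above every other triple has a forbidden type. After identifying points at distance $0$, we get a member of $\A$.

\smallskip
Suppose that $\Gamma$ is not antipodal. Then $c\geq2$, and $\Sigma_{i,j}$ is neither $\{0\}$ nor $\{\delta\}$ when $i+j\geq2$. As long as no label is $0$, each walk between non-adjacent vertices has $i+j\geq2$. So $\alpha\leq\delta-1$ and $\beta\geq1$ in Lemma~\ref{lem:helly}, and we can always take $g\in[1,\delta-1]$, as in Lemma~\ref{lem:amalg}. Since $\Gamma$ is bipartite, none of $(1,1,1)$, $(1,1,\delta)$, $(1,\delta,\delta)$ is in $T$. So the members of $\mathcal S$ have all distances equal to $\delta$, and the completion omits them. It therefore embeds in $\Gamma$.

\smallskip
Suppose finally that $\Gamma$ is antipodal. If $\mathcal S=\emptyset$, we are done. Otherwise $\delta\geq4$ and $L=\{1,\ldots,\delta-1\}$, by Lemmas~\ref{lem:nohenson} and~\ref{lem:levels}. Consider the components of $\G$ with respect to the edges labelled $\delta$, and choose a root in each. Every vertex is at $\bar d$-distance $0$ or $\delta$ from its root, and we give it the sign $+$ or $-$ accordingly. Let $\G'$ be the graph on the roots in which two roots are joined, with label $\bar d$, when $\G$ has an edge between their components.

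The labels of $\G'$ lie in $[1,\delta-1]$, and it has no closed walk of forbidden type. It contains no member of $\mathcal S$. Indeed, after reversing the signs in the components belonging to one of the two cliques, such a member would give a member of $\mathcal H$ in $\G$.

Complete $\G'$ by the procedure above. Every type of a walk between non-adjacent vertices now has $j\geq2$, so $\Sigma_{i,j}$ contains $2$ or $\delta-2$. Hence $\alpha\leq\delta-2$ and $\beta\geq2$, and Lemma~\ref{lem:helly} allows us to take every new label in $[2,\delta-2]$. The completion omits $\mathcal S$, so it embeds in $\Gamma$. Send each positive vertex of $\G$ to the image of its root, and each negative vertex to the antipode of that image. This is a homomorphism from $\G$ to $\Gamma$, and Theorem~\ref{thm:cycles} is proved. \qed

\begin{thebibliography}{ABH{$^+$}26}

\bibitem[ABH{$^+$}26]{Aranda}
A.~Aranda, D.~Bradley-Williams, J.~Hubi\v cka, M.~Karamanlis, M.~Kompatscher, M.~Kone\v cn\'y and M.~Pawliuk.
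Ramsey expansions of metrically homogeneous graphs.
\emph{European J. Combin.}, 132:104255, 2026. arXiv:1707.02612.

\bibitem[ACM21]{ACM}
D.~Amato, G.~Cherlin and H.~D. Macpherson.
Metrically homogeneous graphs of diameter 3.
\emph{J. Math. Log.}, 21, 2021.

\bibitem[BC08]{BC08}
H.-J. Bandelt and V.~Chepoi.
Metric graph theory and geometry: a survey.
\emph{Contemp. Math.}, 453:49--86, 2008.

\bibitem[Cam80]{Cam80}
P.~J. Cameron.
6-transitive graphs.
\emph{J. Combin. Theory Ser. B}, 28:168--179, 1980.

\bibitem[Cam98]{Cam98}
P.~J. Cameron.
A census of infinite distance-transitive graphs.
\emph{Discrete Math.}, 192:11--26, 1998.

\bibitem[Che11]{Che11}
G.~Cherlin.
Two problems on homogeneous structures, revisited.
\emph{Contemp. Math.}, 558:319--415, 2011.

\bibitem[Che22]{Che22}
G.~Cherlin.
\emph{Homogeneous Ordered Graphs, Metrically Homogeneous Graphs, and Beyond. Volume I: Ordered Graphs and Distanced Graphs}.
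Lecture Notes in Logic, Cambridge University Press, 2022.

\bibitem[HKK18]{HKK}
J.~Hubi\v cka, M.~Kompatscher and M.~Kone\v cn\'y.
Forbidden cycles in metrically homogeneous graphs.
arXiv:1808.05177, 2018.

\bibitem[HN19]{HN19}
J.~Hubi\v cka and J.~Ne\v set\v ril.
All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms).
\emph{Adv. Math.}, 356:106791, 2019.

\bibitem[LW80]{LW80}
A.~H. Lachlan and R.~E. Woodrow.
Countable ultrahomogeneous undirected graphs.
\emph{Trans. Amer. Math. Soc.}, 262:51--94, 1980.

\end{thebibliography}

\end{document}
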